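\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\HS{\mathbb H}
\def\Om{\Omega}
\def\la{\lambda}
\def\one{\mathbf 1}
\def\NN{\mathcal N}
\def\LL{\mathcal L}
\def\MM{\mathcal M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{oss}[teo]{Remark}

\title[Optimal sets for long sums of eigenvalues]{Full regularity of the optimal sets for long sums of Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sets of unit volume in $\R^d$ that minimize $\la_1+\dots+\la_k$ are known to be smooth outside a singular set of codimension seven. We prove that, in every dimension, the singular set is empty for all $k\ge k_0(d)$. For such $k$ each optimal set is a smooth radial graph, and these sets converge to the ball in $C^{1,\kappa}$ at a power rate. This proves the conjecture that the ball is the asymptotic minimizer, without any convexity assumption, and gives the second term in the asymptotics of the minimum.
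\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $S_k(\Om)=\la_1(\Om)+\dots+\la_k(\Om)$ be the sum of the first $k$ Dirichlet eigenvalues of $\Om$. We consider the problem
\begin{equation}\label{P}
\min\big\{S_k(\Om)\ :\ \Om\subset\R^d\ \text{open},\ |\Om|=1\big\}.
\end{equation}
We write $U=(u_1,\dots,u_k)$ for the vector of orthonormal eigenfunctions, extended by zero. The present knowledge on the regularity of the solutions is as follows.

\begin{teo}\label{known}
\begin{enumerate}[(i)]
\item (\cite{Bu,MP,BMPV}) Problem \eqref{P} has solutions. They are bounded, and $U$ is Lipschitz on $\R^d$.
\item (Mazzoleni--Terracini--Velichkov \cite{MTV}) For a solution $\Om=\{|U|>0\}$, every boundary point has a Lebesgue density, which is at least $1/2$. The points of density $1/2$ form a relatively open $C^\infty$ hypersurface $Reg(\partial\Om)$, on which $|\nabla U|^2=\Lambda:=2S_k(\Om)/(d|\Om|)$. The rest, $Sing(\partial\Om)$, is empty if $d<d^*$ and has dimension at most $d-d^*$ otherwise. Here $d^*$ is the first dimension with a singular minimizing cone for the one-phase Bernoulli problem.
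\item (\cite{JS,DJ}) One has $5\le d^*\le7$. By the recent preprint \cite{OA}, $d^*=7$.
\end{enumerate}
\end{teo}

As in \cite{MTV}, we always take the representative $\Om=\{|U|>0\}$, since sets of zero capacity do not affect \eqref{P}. Related partial regularity theorems, also for other functionals, are in \cite{CSY,KL1,KL2}. These results come from a blow-up analysis, which cannot exclude singularities for $d\ge7$, because singular minimizing cones exist there. Their constants depend on $k$.

A second question about \eqref{P} is whether the solutions converge to a ball as $k\to\infty$. Freitas \cite{Fr} found the leading term of the minimum. Larson \cite{La} proved convergence when the competitors are required to be convex; see also \cite{FL1}. For general sets the question is recorded as open in \cite{FL2,Ba}.

Our main result removes the singular set for large $k$ and answers this question. With $\omega_d=|B_1|$, put
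\[
W=\frac{\omega_d}{(2\pi)^d},\qquad L=\frac{2W}{d+2},\qquad \sigma=\frac{\omega_{d-1}}{2(d+1)(2\pi)^{d-1}}.
\]

\begin{teo}\label{main}
For every $d\ge2$ there are $k_0$ and $\kappa>0$ such that, if $k\ge k_0$, every solution $\Om^*_k$ of \eqref{P} satisfies $Sing(\partial\Om_k^*)=\emptyset$. Moreover, up to a translation,
\[
\Om_k^*=\big\{t\theta:\ \theta\in\partial B_1,\ 0\le t<\omega_d^{-1/d}+\psi_k(\theta)\big\},\qquad \psi_k\in C^\infty(\partial B_1),\quad \|\psi_k\|_{C^{1,\kappa}}\le k^{-\kappa},
\]
and
\begin{equation}\label{twoterm}
S_k(\Om_k^*)=\frac{d}{d+2}\,W^{-\frac2d}\,k^{1+\frac2d}+d\,\omega_d^{\frac1d}\,\sigma\,W^{-1-\frac1d}\,k^{1+\frac1d}+O\big(k^{1+\frac1d-\kappa}\big).
\end{equation}
\end{teo}

\begin{proof}[Proof of Theorem \ref{main}]
Dilate $\Om_k^*$ by $R=(k/W)^{1/d}$. Proposition \ref{flat} gives \eqref{twoterm} and places the boundary within $CR^{1-\alpha}$ of a sphere, which we center at the origin. By Proposition \ref{final}, the boundary is smooth, has bounded curvature, and its outer normal at $x$ is within $R^{-c}$ of $x/|x|$. Hence every ray from the origin crosses it exactly once. Scaling back, $\|\psi_k\|_{C^1}\le CR^{-c}$ and $\|\psi_k\|_{C^2}\le CR$, and we interpolate.
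\end{proof}

After this dilation the wavelength of $u_k$ is of order one. The set then almost minimizes the deficit $D(\Om)=L|\Om|-\sum_j(1-\la_j(\Om))_+$ in the Berezin--Li--Yau inequality. For large smooth sets $D\approx\sigma\Per$, but a boundary with structure at the scale of the wavelength could conceivably be cheaper. The main new ingredient, Theorem \ref{half}, says that it is not: the half-space minimizes $D$ under arbitrary bounded perturbations. From this we deduce that $\partial\Om$ is flat at all scales above the wavelength. The remainder in Theorem \ref{half} also charges a fixed amount of energy to each unit cell where $\partial\Om$ is not a smooth flat graph. We show that all these cells can be repaired together at a smaller cost, so there are none.

\medskip
\noindent{\bf Further remarks and comments.}
The function $\psi_k$ cannot be dropped, since the ball fails to solve \eqref{P} for infinitely many $k$ \cite{Ba}. We do not decide whether singular points occur for $d\ge7$ and one of the finitely many $k<k_0(d)$, and our $k_0$ is not explicit. The result of \cite{OA} is not used.

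For Riesz means of order at least $3/2$, boundary corrections to Berezin's inequality follow from the sharp Lieb--Thirring inequality of Laptev and Weidl; see \cite{GLW}. That tool is not available for sums of eigenvalues, and we use a sum rule for a Weyl function instead. The idea that an uncertainty principle bounds $D$ from below appears in \cite{FLP}. We also borrow the singular value estimate of \cite{HKNSV}, the penalization of \cite{CL}, the Rellich identity for rough surfaces as in \cite{CM}, perturbative $L^p$ estimates in the spirit of \cite{CP}, and Lipschitz truncation \cite{AF}. The last two steps of Section \ref{s:reg} follow the scheme of \cite{MTV}.

\medskip
\noindent{\bf Plan of the paper.}
Section \ref{s:D} localizes $D$ and Section \ref{s:half} proves the minimality of the half-space. Section \ref{s:unif} contains estimates on the optimal sets that are uniform in $k$. Section \ref{s:flat} proves flatness at large scales, and Section \ref{s:reg} gives a criterion for smoothness at unit scale. Section \ref{s:graph} linearizes the optimality condition on graphs. Section \ref{s:final} removes the bad cells.

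\medskip
\noindent{\bf Preliminaries and notations.}
We set $n=d-1$, $x=(x',x_d)$ and $\HS=\{x_d>0\}$. Primes mark balls and derivatives in $\R^n$. Unless indicated, $c,C>0$ depend only on $d$. A factor $r^{a+}$ in an upper bound stands for $C_\eps r^{a+\eps}$, for every $\eps>0$; a factor $r^{a-}$ in a lower bound is read similarly. We write $\#S$ for the number of closed unit lattice cubes that meet $S$. When an open set is defined by pasting, we take the interior. A \emph{$\tau$-shear} is a map $(x',x_d)\mapsto(x',x_d-g(x'))$ with $\mathrm{Lip}\,g\le\tau\le1$.

For $A$ open, $H_A$ is the Dirichlet Laplacian, and its functions are extended by zero to $L^2(\R^d)$. We put
\[
f(\la)=(1-\la)_+,\qquad \mathsf b=\min\{1,(-\Delta'-1)_+\},\qquad \mathsf w_x(y)=e^{-|x-y|^2},
\]
and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. We use the following known facts.
\begin{enumerate}[(F1)]
\item $-\Tr(\mu-H_A)_+=\min_{0\le\gamma\le1}\Tr(H_A-\mu)\gamma$, and $S_k(A)=\max_\mu\{k\mu-\Tr(\mu-H_A)_+\}$. The maximum is attained at $\mu=\la_k(A)$.
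\item $S_k(A)\ge\frac d{d+2}k\,(k/W|A|)^{2/d}$ (Berezin, Li--Yau \cite{LY}), and $\la_k(A)\le(1+\frac4d)S_k(A)/k$ (Yang, see \cite{As}).
\item The heat kernel of $H_A$ is dominated by the free one. By finite propagation speed, if the Fourier transform of $g(\tau^2)$ is supported in $(-\rho,\rho)$, the kernel of $g(H_A)$ near $(x,x)$ depends only on $A\cap B_\rho(x)$. If $B_t(x)\subset A$, $t\ge1$ and $\mu\le2$, the kernel of $\one(H_A<\mu)$ and its derivatives at $(x,x)$ differ from the free ones by $O(1/t)$ (the interior Weyl law; see \cite{Sa}).
\item If two self-adjoint operators differ by an operator with singular values $s_j$, their spectral shift function has $L^p$ norm at most $\sum_js_j^{1/p}$, for $1\le p<\infty$ \cite{CHN}.
\item $\Tr f(H_{B_t})=L|B_t|-\sigma\Per(B_t)+O(t^{n-c})$ as $t\to\infty$ \cite{FG}.
\item For each $F$ of finite measure there is a ball $B$ of the same volume with $(|F\triangle B|/|B|)^2\le C(\Per F/\Per B-1)$ \cite{FMP}.
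\item Let $\eps\le c$ and $\Per(F;B_1)\le\Per(F';B_1)+\eps^2|F\triangle F'|$ whenever $F\triangle F'\Subset B_1$. Then $F$ and its complement satisfy volume density estimates. If $F$ agrees with $\HS$ in $B_1\cap\{|x_d|>\eps\}$, then $\partial F\cap B_{1/4}$ is a graph with $C^{1,1/4}$ norm at most $C\eps$ \cite[Part III]{Ma}.
\end{enumerate}

\section{Localization of the Berezin deficit}\label{s:D}

Fix an even Schwartz function whose Fourier transform is supported in $(-1,1)$ and equals $1$ near $0$. For $\rho\ge1$, let $f_\rho(\tau^2)$ be the mollification of $f(\tau^2)$ with this function at scale $1/\rho$. Since $f(\tau^2)$ is piecewise polynomial,
\begin{equation}\label{frho}
|(f-f_\rho)'(\la)|\le C_j(1+\rho|\sqrt\la-1|)^{-j}\quad\text{for every }j.
\end{equation}
For open sets with bounded symmetric difference we define
\[
e^A_\rho(x)=\one_A(x)f_\rho(-\Delta)(0,0)-f_\rho(H_A)(x,x),\qquad D_\rho(A,A')=\int(e_\rho^A-e_\rho^{A'})\,dx .
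\]
By (F3), $|e_\rho^A|\le C$, and $e_\rho^A(x)$ depends only on $A\cap B_\rho(x)$ and vanishes if $B_\rho(x)\cap\partial A=\emptyset$. The method of images gives $\sigma_\rho:=\int e_\rho^{\HS}dx_d=\sigma+O(1/\rho)$. We call $x$ \emph{$\delta$-mixed} for $A$ if both $A$ and its complement have measure at least $\delta$ in $B_{1/\delta}(x)$.

\begin{prop}\label{D}
Let $N=\#(A\triangle A')<\infty$.
\begin{enumerate}
\item The limit $D(A,A')=\lim_{\rho\to\infty}D_\rho(A,A')$ exists. It satisfies $|D|\le CN$ and $|D-D_\rho|\le\rho^{-1+}N$. For bounded $A$, $D(A):=D(A,\emptyset)=L|A|-\Tr f(H_A)$.
\item If $A=A'$ outside a ball or box $Q$, one may replace $N$ in (1) by $M\log(2+M)$, where $M=\#\partial Q+\#((\partial A\cup\partial A')\cap Q)$. If $A'=\emptyset$, one may take $M=\#\partial A$.
\item If $\Phi$ is a $\tau$-shear, then $|D_\rho(\Phi A,\Phi A')-D_\rho(A,A')|\le C\tau\rho^dN$.
\item Let $A$ be bounded, or have bounded complement, in which case $D(A):=D(A,\R^d)$. Then
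\[
c_\delta\,\#\{x:\ x\text{ is $\delta$-mixed}\}\le D(A)\le C\,\#\partial A.
\]
\end{enumerate}
\end{prop}

For bounded $A$ let $\xi_A(\la)=\Tr\one(H_A\le\la)-W|A|\la^{d/2}$. Put $[\xi]_p=\sup_{T\ge1}T^{-d/2-1/p}\|\xi\|_{L^p(0,T)}$.

\begin{lemma}\label{ssf}
The singular values of $e^{-H_A}-e^{-H_{A'}}$ satisfy $s_j\le C\exp(-c(j/N)^{1/d})$. For bounded sets and $p<\infty$,
\[
[\xi_A-\xi_{A'}]_p\le C_pN,\qquad [\xi_A]_p\le C_p\,\#\partial A\,\log(2+\#\partial A).
\]
\end{lemma}

\begin{proof}
We argue as in \cite{HKNSV}. Let $O$ be the $t$-neighborhood of $A\triangle A'$, with $t\ge1$, so that $|O|\le CNt^d$. By the Feynman--Kac formula, replacing $A,A'$ by $A\cap O,A'\cap O$ changes the difference of the semigroups only through paths of diameter at least $t$. The change has norm at most $Ce^{-ct^2}$. By (F2), $s_{2j}\le2\exp(-c(j/Nt^d)^{2/d})+Ce^{-ct^2}$, and we optimize in $t$. Then (F4), applied after a dilation by $\sqrt T$, bounds $\xi_A-\xi_{A'}$.

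Let $M=\#\partial A$ and let $A_0$ be the union of the unit cubes contained in $A$. Then $\#(A\triangle A_0)+\Per A_0\le CM$. Let $A_j$ be the union of the dyadic cubes of side $2^j$ that are more than half filled by $A_0$. It is empty for $j\ge C\log(2+M)$. By the relative isoperimetric inequality, $A_j$ and $A_{j+1}$ differ in at most $CM2^{-jn}$ cubes of side $2^{j+1}$. Remove from both sets the boundaries of the children of these cubes. This changes $\xi$ by $O(M)$. The resulting sets differ only by components that are cubes, each with $[\xi]_p\le C2^{jn}$. Thus $[\xi_{A_j}-\xi_{A_{j+1}}]_p\le C_pM$, and we sum over $j$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{D} (1)--(3)]
For bounded $A$ we have $L|A|-\Tr f(H_A)=\int f'\xi_A$ and $\int e_\rho^A=\int f_\rho'\xi_A$. So (1) follows from \eqref{frho}, Lemma \ref{ssf} and H\"older's inequality. Unbounded sets can be intersected with a large ball without changing $D_\rho$. For (2), first remove $\partial Q$ from both sets.

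For (3), pass from $A$ to $A'$ in $2N$ steps, each confined to one cube. In each step we may intersect the sets with a ball of radius $C\rho$. The shear preserves volume and multiplies each eigenvalue by $1+O(\tau)$. So it changes $\Tr f_\rho$ by $O(\tau\rho^d)$.
\end{proof}

\begin{oss}\label{approx}
The bound $|D-D_\rho|\le\rho^{-1+}N$ also holds on large flat tori, with the same proof. Hence $D(A,A')$ is the limit of the corresponding differences for sets truncated or periodized far away. It is also continuous when $A$ is exhausted from inside, with changes in a fixed bounded region.
\end{oss}

\begin{proof}[\bf Proof of Proposition \ref{D} (4)]
We work on a large torus, with $L$ replaced by $f(-\Delta)(0,0)$. Let $\Pi=\one(-\Delta<1)$. For the upper bound, test (F1) with $\phi\Pi\phi$, where $\phi=\min\{1,\dist(\cdot,A^c)\}$.

For the lower bound let $\gamma=\one(H_A<1)$ and $g(\la)=\min\{1,(\la-1)_+\}$. Then
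\[
D(A)=\Tr f(-\Delta)(\one_A-\gamma)+\Tr(-\Delta-1)_+\gamma\ge\|(\one_A-\gamma)f(-\Delta)\|_{HS}^2+\|\gamma g(-\Delta)\|_{HS}^2 .
\]
The functions $\mathsf w_x^2$, one for each cube, have a bounded sum. So it suffices to bound
\[
\|(\one_A-\gamma)f(-\Delta)\mathsf w_0\|_{HS}+\|\gamma g(-\Delta)\mathsf w_0\|_{HS}
\]
from below when $0$ is $\delta$-mixed. Suppose this tends to zero along a sequence of sets in growing tori. Take weak limits $\theta$ of $\one_A$ and $\gamma_\infty$ of $\gamma$. Then $(\theta-\gamma_\infty)\Pi=0$ and $\gamma_\infty(1-\Pi)=0$, so $\gamma_\infty=\theta\Pi$. This operator is self-adjoint and the kernel of $\Pi$ is nonzero a.e., so $\theta$ is constant. For each test function $\psi$, the functions $\gamma\psi$ are bounded in $H^1$ and vanish outside $A$. Hence $(1-\theta)\gamma_\infty=0$. Thus $\theta\in\{0,1\}$, which contradicts mixedness.
\end{proof}

\section{Minimality of the half-space}\label{s:half}

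\begin{teo}\label{half}
If $A$ is open and $A\triangle\HS$ is bounded, then $D(A,\HS)\ge\|\mathsf b f(H_A)\|_{HS}^2$.
\end{teo}

\begin{proof}
\emph{Step 1: reduction to finitely many channels.} Write $t=x_d$ and fix $T$ with $A\triangle\HS\subset\{|t|<T\}$. By Remark \ref{approx} and the weak lower semicontinuity of the norm, we may assume that $A$ is a finite union of open boxes. We may also replace $\R^n$ by a large torus $\mathbb T$ and cut all sets at height $T'$. We let $T'\to\infty$ first.

The operator $V=(1+\Delta')_+$ on $L^2(\mathbb T)$ has finite rank. The constant $L_{\mathbb T}=\frac2{3\pi}V^{3/2}(x',x')$ tends to $L$ as $\mathbb T$ grows. Let $P_t$ be multiplication by the indicator of the slice of $A$ at height $t$, and let $Q_t=1-P_t$. Let $\widetilde H_s$ be the operator of the form
\[
\int\big(\|u'\|^2-\langle Vu,u\rangle\big)\,dt,\qquad u\in H^1_0\big((-T,T');L^2(\mathbb T)\big),\quad Q_tu(t)=0\ \text{ for a.e. }t<s.
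\]
It corresponds to the set $A\cup\{t>s\}$, which is a slab for $s=-T$ and equals $A$ for $s=T$. Since $-\Delta-1=-\partial_t^2-V+(-\Delta'-1)_+$, testing with $\one(H_A<1)$ gives
\[
-\Tr f(H_A)\ge-\Tr(\widetilde H_T)_-+\|\mathsf bf(H_A)\|_{HS}^2 .
\]
For a long slab, both $\Tr f(H)$ and $\Tr\widetilde H_-$ equal $L_{\mathbb T}$ times its volume, minus $\frac12\Tr V$, plus $o(1)$. It therefore suffices to prove
\begin{equation}\label{sweep}
\liminf_{T'\to\infty}\big[\Tr(\widetilde H_{-T})_--\Tr(\widetilde H_T)_-\big]\ge\frac2{3\pi}\int_{-T}^T\Tr(Q_sV^{3/2})\,ds=L_{\mathbb T}\,\big|\{t>-T\}\setminus A\big| .
\end{equation}
There are finitely many $P_t$, and they commute. So $\Ran V$ lies in a finite-dimensional space $\mathcal K$ that is invariant under all of them. On $\mathcal K^\perp$ the form is nonnegative. From now on we restrict to $\mathcal K$.

\emph{Step 2: differentiation in $s$.} Fix $\eta\in(0,1)$ and let $E(s)=-\Tr(\widetilde H_s-\eta)_-$. This function is nondecreasing. By Hadamard's formula, for a.e.\ $s$,
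\[
E'(s)\ge\sum_{\la_j<\eta}\|Q_su_j'(s+)\|^2,
\]
where $(\la_j,u_j)$ are the eigenpairs of $\widetilde H_s$.

Fix $s$ near which $P_t=P$ is constant, and $\phi\in\Ran Q_s$. For $z\notin[-1,\infty)$, solve $(\widetilde H_s-z)u=0$ with the condition $Q_su(s+)=0$ replaced by $Q_su(s+)=\phi$. By Green's formula, $F(z)=\langle\phi,u'(s+)\rangle$ is a Herglotz function with measure $\sum_j|\langle\phi,u_j'(s+)\rangle|^2\delta_{\la_j}$.

Let $\mathsf M(z)=P\mathsf M(z)P$ be the Neumann-to-Dirichlet matrix at $s$ of the problem on $(-T,s)$. It is meromorphic, and Hermitian for real $z$. We have $u(s+)=\phi+\mathsf Mu'(s+)$. With $\mathsf K=\sqrt{-V-z}$ we also have $u'(s+)=-\mathsf K\coth((T'-s)\mathsf K)\,u(s+)$. So, as $T'\to\infty$, $F$ converges to
\[
F_\infty(z)=-\langle\phi,(\mathsf K^{-1}+\mathsf M)^{-1}\phi\rangle,
\]
and its measure converges vaguely to the measure $\mu$ of $F_\infty$. We compare $F_\infty$ with $F_0=-\langle\phi,\mathsf K\phi\rangle$, whose measure is $d\mu_0=\pi^{-1}\langle\phi,(V+\la)_+^{1/2}\phi\rangle\,d\la$.

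\emph{Step 3: the sum rule.} For $z=\la+i0$ with $\la>0$ we have $\mathsf K=-i\mathsf k$, where $\mathsf k=\sqrt{V+\la}>0$. Near such points $\im(\mathsf K^{-1}+\mathsf M)\ge\im\mathsf K^{-1}>0$, so $F_\infty$ is bounded there. With $X=\mathsf k^{1/2}\mathsf M\mathsf k^{1/2}$,
\[
\im F_\infty=\langle\mathsf k^{1/2}\phi,(1+X^2)^{-1}\mathsf k^{1/2}\phi\rangle\le\langle\phi,\mathsf k\phi\rangle .
\]
Hence $\mu\le\mu_0$ on $(0,\infty)$.

As $z\to-\infty$ we have $0\le\mathsf M\le C|z|^{-1/2}$. Also $\|P\mathsf K\phi\|=O(|z|^{-1/2})$, because $P\phi=0$. Therefore
\[
0\le F_\infty-F_0\le\langle\mathsf K\phi,\mathsf M\mathsf K\phi\rangle=O(|z|^{-3/2}).
\]
Neither Herglotz function has a linear term, so $(F_\infty-F_0)'=\int(\la-z)^{-2}d(\mu-\mu_0)$. Since $\mu-\mu_0$ has a sign on $(0,\infty)$, we may integrate from $-\infty$ and obtain $F_\infty-F_0=\int(\la-z)^{-1}d(\mu-\mu_0)$. Multiply by $|z|$ and use monotone convergence. This shows that $\mu-\mu_0$ has total mass zero. Consequently
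\[
\mu((-\infty,\eta))\ge\mu_0((-\infty,\eta))\ge\tfrac2{3\pi}\langle\phi,V^{3/2}\phi\rangle .
\]

Sum over an orthonormal basis of $\Ran Q_s$ and apply Fatou's lemma in $s$. This gives \eqref{sweep} with $\widetilde H-\eta$ in place of $\widetilde H$. By bracketing at $t=T$, the counting functions of $\widetilde H_{\pm T}$ differ on $[0,1]$ by an amount bounded independently of $T'$. So we may let $\eta\to0$.
\end{proof}

\section{Uniform estimates on the optimal sets}\label{s:unif}

From now on $k$ is large and $\Om$ is a solution of \eqref{P}, dilated so that $|\Om|=R^d=k/W$. By scaling, $\Om$ minimizes $S_k+\Lambda|\cdot|$. Let $\gamma$ be the projection onto the span of $u_1,\dots,u_k$, so that $\gamma(x,x)=|U(x)|^2$.

\begin{prop}\label{unif}
\begin{enumerate}
\item $|U|+|\nabla U|\le C$, and $\sup_{B_r(x)}|U|\ge cr$ for $x\in\overline\Om$ and $r\le1$.
\item $|\Lambda-L|\le C/R$, $\ \#\partial\Om\le CR^n$, and $|\la_k(\Om)-1|\le R^{-1+}$.
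\item If $\#\partial\Om'\le CR^n$ and $N=\#(\Om\triangle\Om')\le R^d/2$, then $D(\Om,\Om')\le R^{-1+}N$.
\item Let $x\in\partial\Om$ and $C\le r\le R$. Then $\#(\partial\Om\cap B_r(x))\le r^{n+}$, and both $\Om$ and its complement have measure at least $r^{d-}$ in $B_r(x)$. For $1\le t\le r$, the $t$-neighborhood of $\partial\Om$ has measure at most $r^{n+}t$ in $B_r(x)$, and at most $R^{n+}t$ in total.
\end{enumerate}
\end{prop}

\begin{proof}
By (F2) and comparison with a cube, $S_k(\Om)=\frac d{d+2}k+O(R^n)$. Hence $|\Lambda-L|\le C/R$ and $\la_k\le C$. By (F1),
\begin{equation}\label{DS}
D(\Om)\le S_k(\Om)-\tfrac d{d+2}k\le CR^n .
\end{equation}
We use two comparisons, in which $\mu'=\la_k(\Om')$. If $\Om'\supset\Om$, then
\begin{equation}\label{add}
\Tr(\mu'-H_{\Om'})_+(1-\gamma)+\Tr(H_{\Om'}-\mu')_+\gamma=S_k(\Om)-S_k(\Om')\le\Lambda|\Om'\setminus\Om| .
\end{equation}
If $0\le\phi\le1$ is Lipschitz and $\Om'=\Om\cap\{\phi>0\}$, testing (F1) with $\phi\gamma\phi$ gives
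\begin{equation}\label{remove}
\Lambda|\Om\setminus\Om'|\le S_k(\Om')-S_k(\Om)\le\int|\nabla\phi|^2|U|^2+\int(1-\phi^2)\sum_{j\le k}(\mu'-\la_j)u_j^2 .
\end{equation}

(1) The heat kernel bound gives $|U|\le C$. The bounded function $Z=|\nabla U|^2+(\la_k+1)|U|^2$ satisfies $\Delta Z\ge2Z-C$ in $\Om$ and equals $\Lambda$ on $Reg(\partial\Om)$. The singular set is polar by Theorem \ref{known}. So $Z\le C$ by the maximum principle.

If $\Om'$ contains $\Om$ minus a unit ball, then \eqref{remove} and Yang's inequality give $\mu'\le C$. Let $m(r)=r^{-1}\sup_{B_r(x)}|U|$ and $r\le1/2$. By \eqref{remove}, $|\Om\cap B_r(x)|\le Cr^dm(2r)^2$. Since $\Delta|U|^2\ge-C|U|^2$, the mean value inequality yields $m(r/2)\le Cm(2r)^2$. So if $m$ is small at one scale, then $U(x)=0$. This proves (1).

(2) Let $x\notin\Om$, $\Om'=\Om\cup B_\ell(x)$ and $\delta=|\Om'\setminus\Om|\le1$. By (F2), $\mu'\ge1/3$, so \eqref{add} gives $\|(1-\gamma)\one(H_{\Om'}\le1/4)\|\le C\sqrt\delta$. Let $\psi$ be a standard bump on $B_\ell(x)$ with $\psi(x)=1$. For every $j$,
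\[
\|\psi-\gamma\psi\|_2\le C\sqrt\delta\,\|\psi\|_2+4^j\|\Delta^j\psi\|_2\le C_j\ell^{d/2}(\sqrt\delta+\ell^{-2j}).
\]
On the other hand, $\psi-\gamma\psi$ equals $1$ at $x$ and is $C\ell^{d/2}$-Lipschitz by (1). So its norm is at least $c\ell^{-d^2/4}$. Fixing $j$ and $\ell$ large, we get $\delta\ge c$.

Together with (1), this shows that every boundary point is $c$-mixed. Then \eqref{DS} and Proposition \ref{D}(4) give $\#\partial\Om\le CR^n$. If $|A|=R^d$, then $|\xi_A(\la)|\ge k|\la^{d/2}-1|$ between $1$ and $\la_k(A)$. So Lemma \ref{ssf} gives
\begin{equation}\label{fermi}
|\la_k(A)-1|\le R^{-1+}\quad\text{whenever }|A|=R^d\text{ and }\#\partial A\le CR^n.
\end{equation}

(3) Choose $t$ with $|t\Om'|=R^d$, so that $|t-1|\le CN/R^d$. Let $\mu=\la_k(t\Om')$. By (F1), the inequality $S_k(\Om)\le S_k(t\Om')$ implies $t^{-2}\int_0^{t^2\mu}\xi_{\Om'}\le\int_0^\mu\xi_\Om$. By Lemma \ref{ssf},
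\[
D(\Om,\Om')=\int_0^1(\xi_{\Om'}-\xi_\Om)\le C_pN|\mu-1|^{1-1/p}+R^{n+}|t-1|^{1-1/p}.
\]
We conclude by \eqref{fermi}, taking $p$ large.

(4) It suffices to treat $r\le cR$. Let $K$ be $\Om$ or its complement. Let $v(t)$ and $M(t)$ count the unit cubes centered in $B_t(x)$ that meet $K$ and $\partial\Om$, respectively. Take $C\le\rho\le t$ and $\tau\in(t,t+\rho)$. Obtain $\Om'$ from $\Om$ by deleting $B_\tau(x)$ from the phase $K$. Obtain $A,A'$ from $\Om,\Om'$ by deleting from $K$ everything outside $B_{\tau+2\rho}(x)$. Then $D_\rho(A,A')=D_\rho(\Om,\Om')$. By (3) and Proposition \ref{D},
\[
cM(t)\le D(A)\le C\,\#\partial A'+\rho^{-1+}v(t+4\rho).
\]
The mean of $\#\partial A'$ over $\tau$ is at most $C(M(t+4\rho)-M(t-\rho))+Cv(t+4\rho)/\rho$. Hence
\[
M(t-\rho)\le(1-c)M(t+4\rho)+\rho^{-1+}v(t+4\rho).
\]
Iterate this $ct^\eps$ times with $\rho=t^{1-\eps}$, and use $M(t)\le Cv(t+C)$. We find $M(t)\le t^{-1+}v(2t)$. In particular $M(t)\le t^{n+}$.

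The isoperimetric inequality gives $v(t)^{1-1/d}\le C(M(2t)+v(2t)/t)\le t^{-1+}v(4t)$. By induction, $v(t)\ge t^{d-}$. Since boundary points are mixed, the volume bounds follow. The relative isoperimetric inequality then gives $M(t)\ge t^{n-}$. A packing argument proves the last two claims.
\end{proof}

\section{Flatness at large scales}\label{s:flat}

\begin{prop}\label{flat}
There are $\alpha\in(0,1/4)$ and $C_1$, depending only on $d$, and a ball $B$ with $|B|=R^d$, such that:
\begin{enumerate}
\item $S_k(\Om)=\frac d{d+2}k+\sigma\Per B+O(R^{n-\alpha})$, and $\Om\triangle B$ lies within $CR^{1-\alpha}$ of $\partial B$.
\item Take coordinates centered at any point of $\partial\Om$, with $e_d$ pointing to the center of $B$. For $x,y\in B_{10\sqrt R}$ with $x\in\partial\Om$,
\begin{equation}\label{H}
\text{if}\quad|y_d-x_d|>C_1(1+|y'-x'|)^{1-\alpha},\quad\text{then}\quad y\in\Om\iff y_d>x_d .
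\end{equation}
\end{enumerate}
\end{prop}

In this section $C\le\ell\le R^{1/10}$, $\varphi$ is a standard mollifier at scale $\ell^5$, and $u=\one_\Om*\varphi$. We use Proposition \ref{unif}(4) without further mention.

\begin{lemma}[Lower bound]\label{lower}
$\sigma|\nabla u|\le e^\Om_\ell*\varphi+\ell^{-6+}\,\one_{\{\dist(\cdot,\partial\Om)<2\ell^5\}}$.
\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $s=\ell^3$ with an axis $e$. Let $Q^\pm$ be its top and bottom faces. Let $Y$ be the set of points within $C\ell$ of both $\partial Q$ and $\partial\Om$. We claim that
\begin{equation}\label{cube}
\sigma\big(|\Om\cap Q^+|-|\Om\cap Q^-|\big)\le\int_Qe^\Om_\ell+C|Y|+s^{n+}/\ell .
\end{equation}
The last term is not needed if $\dist(Q,\partial\Om)>\ell$.

Take $Q=[0,s]^d$ and $e=e_d$. Extend $\Om\cap Q$ by even reflections in the lateral faces to about $s^n$ copies of $Q$, filling a box of width $s^2$. Let $A$ be this set inside the box and $\HS$ outside. By Theorem \ref{half} and Proposition \ref{D}(2), $D_\ell(A,\HS)\ge-s^{2n+}/\ell$. The column through each copy contributes
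\[
\int_Qe_\ell^\Om+\sigma_\ell\big(|\Om\cap Q^-|+|Q^+\setminus\Om|-s^n\big)+O(|Y|)
\]
to $D_\ell(A,\HS)$. The outer wall adds $O(\ell s^{2n-1})$. This proves \eqref{cube}.

Average \eqref{cube} over the translates of $Q$ with weight $s^{-d}\varphi$. With $Q$ centered at $0$ and $\tilde\varphi=s^{-d}\one_Q*\varphi$, we get
\[
\sigma\,\partial_e(\one_\Om*\tilde\varphi)\le e_\ell^\Om*\tilde\varphi+\ell^{-5+}(\ell^2/s+1/\ell).
\]
Replacing $\tilde\varphi$ by $\varphi$ changes both sides by at most $\ell^{1+}s/\ell^{10}$. The direction $e$ is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{flat} (1)]
Let $B$ be any ball of volume $R^d$, and take $\ell=R^{1/10}$. Lemma \ref{lower}, Proposition \ref{D}(2), \eqref{DS}, (F1) and (F5) give
\[
\sigma\int|\nabla u|-R^{n-1/10+}\le D(\Om)\le S_k(\Om)-\tfrac d{d+2}k\le S_k(B)-\tfrac d{d+2}k\le\sigma\Per B+CR^{n-c}.
\]
Also $\|u-\one_\Om\|_1\le R^{d-1/2+}$. By the coarea formula, some level set $F$ of $u$ satisfies $|F\triangle\Om|\le R^{d-1/4+}$ and $\Per F\le(1+3R^{-1/4})\int|\nabla u|$. Now (F6) gives the expansion of $S_k$, and $|\Om\triangle B|\le R^{d-c}$ for a suitable $B$. By the density estimates, $\Om\triangle B$ lies within $R^{1-2\kappa_1}$ of $\partial B$, for some $\kappa_1\in(0,1/4)$.
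\end{proof}

\begin{lemma}[Almost minimality]\label{upper}
Let $b=\kappa_1/20$, $C\le r\le R^{1-\kappa_1}$ and $\ell=r^b$. Let $B_r$ be centered on $\partial\Om$. If $v\in BV(\R^d;[0,1])$ equals $u$ outside $B_r$, then $|Du|(\overline B_r)\le|Dv|(\overline B_r)+r^{n-b+}$.
\end{lemma}

\begin{proof}
We may assume $|Dv|(B_{3r})\le|Du|(B_{3r})\le r^{n+}$. Mollify $v$ at scale $r/\ell^2$, and let $w$ be the piecewise affine interpolant of the result on a regular triangulation of mesh $r/\ell^6$. Interpolation changes the gradient by at most $C/(r\ell^2)$, and $\mathrm{Lip}\,w\le C\ell^2/r$.

The integral $\int_0^1e_\ell^{\{w>\tau\}}(x)\,d\tau$ equals $\sigma_\ell|\nabla w(x)|$ if $B_\ell(x)$ lies in one simplex. It is $O(\ell\,\mathrm{Lip}\,w)$ at the other points, which fill a volume $O(\ell^7r^n)$ in $B_{2r}$.

For $\tau\in(0,1)$ and $t\in(\frac32r,2r)$, let $\Om'$ equal $\{w>\tau\}$ in $B_t$ and $\Om$ outside. The number $\#(\partial\Om'\cap B_{3r})$ is at most $C\ell^6r^n\le CR^n$, and its mean in $\tau$ is at most $r^{n+}$. By Propositions \ref{unif}(3) and \ref{D}(2), the mean of $D_\ell(\Om,\Om')$ is at most $r^{n+}/\ell$.

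Near $\partial B_t$, the sets $\Om$ and $\{w>\tau\}$ agree and are locally trivial, except within $Cr/\ell^2$ of $\partial\Om$. So the $\ell$-neighborhood of $\partial B_t$ contributes at most $(\ell/r)\,r^{d+}/\ell^2$ on average in $t$. Therefore, on average in $t$,
\[
\int_{B_t}e_\ell^\Om\le\sigma\int_{B_t}|\nabla w|+r^{n+}/\ell\le\sigma|Dv|(B_t)+r^{n+}/\ell .
\]
By Lemma \ref{lower}, the left side is on average at least $\sigma|Du|(B_t)-r^{n+}/\ell$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{flat} (2)]
In the class of Lemma \ref{upper}, let $v$ minimize $|Dv|(\overline B_r)+r^{-1-b/2}\|v-u\|_1$. The lemma gives $\|v-u\|_1\le r^{d-b/2+}$. By the coarea formula, the level sets of $v$ are almost minimizers in $B_r$ in the sense of (F7), with $\eps^2=r^{-b/2}$ after scaling. One of them, $F$, satisfies $|(F\triangle\Om)\cap B_r|\le r^{d-b/2+}$. By the density estimates for both sets, $\partial F$ and $\partial\Om$ are within $r^{1-c}$ of each other in $B_{r/2}$.

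For $x\in\partial\Om$, let $\mathrm{fl}(x,r)$ be the least $\eps$ such that $\Om$ agrees in $B_r(x)$ with a half-space through $x$, outside the $\eps r$-neighborhood of its boundary. Applying (F7) to $F$, we find $\theta=\theta(d)\in(0,1)$ such that
\[
\mathrm{fl}(x,\theta r)\le\tfrac12\mathrm{fl}(x,r)+Cr^{-c}\qquad\text{if }\ \mathrm{fl}(x,r)\le c\ \text{ and }\ C\le r\le R^{1-\kappa_1}.
\]
At $r=R^{1-\kappa_1}$ the flatness is $O(R^{-\kappa_1})$ in the direction $e_d$, by (1). Hence $\mathrm{fl}(x,r)\le Cr^{-\alpha}$ for $1\le r\le R^{1-\kappa_1}$, with a small $\alpha$. Summing the changes of direction between consecutive scales, we see that $e_d$ can be used at every scale. This is \eqref{H}.
\end{proof}

\section{A criterion for smoothness at unit scale}\label{s:reg}

We now show that the remainder in Theorem \ref{half} detects every place where $\partial\Om$ is not a smooth flat graph.

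\begin{prop}\label{crit}
Let $k\to\infty$ and $r_k\to\infty$. Let $\Om_k$ be optimal sets with $0\in\partial\Om_k$ that satisfy \eqref{H} in $B_{r_k}$. Let $\Phi_k$ be $o(1)$-shears fixing $0$, and let $A_k$ be open sets equal to $\Phi_k\Om_k$ in $B_{r_k}$. Suppose that $\|\mathsf bf(H_{A_k})\mathsf w_0\|_{HS}\to0$. Then, in every fixed ball, $\Om_k$ is eventually the epigraph of a function $h_k$, and $h_k\to0$ in $C^j$ for every $j$.
\end{prop}

\begin{proof}
We pass to subsequences freely. By domination and local compactness, $(H_{\Om_k}+1)^{-1}$ converges strongly to $(H+1)^{-1}$, where $H$ is self-adjoint on a closed subspace. The sets $A_k$ give the same limit. Hence $\mathsf bf(H)=0$.

By Proposition \ref{unif}, the kernels of $\gamma$ converge locally uniformly to that of an operator $\gamma_\infty\ge\one(H<1)$. Put $\varrho(x)=\gamma_\infty(x,x)$ and $O=\{\varrho>0\}$. The Lipschitz and non-degeneracy bounds imply that $0\in\partial O$, that $|\partial O|=0$, and that $\Om_k\to O$ locally, in $L^1$ and in the Hausdorff sense.

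\emph{Step 1: the spectrum below $1$ is that of a union of slabs.} The elements of $\mathcal V=\Ran\one(H<1)$ are continuous and vanish outside $O$. They are analytic in $x'$, since their tangential frequencies lie in the unit ball. Let $I$ be the open set of heights at which some element of $\mathcal V$ does not vanish identically, and let $\Sigma=\R^n\times I$. Then $\mathcal V\subset H^1_0(\Sigma)$ and $|\Sigma\setminus O|=0$. By \eqref{H} and (F3), $(C,\infty)\subset I\subset(-C,\infty)$. Write $I$ as the disjoint union of its unbounded component $(t_0,\infty)$ and a set $I_-$.

Let $\Om_k'=\Om_k\cup\Sigma_k$, where the bounded open sets $\Sigma_k$ exhaust $\Sigma$ slowly. Then $|\Om_k'\setminus\Om_k|\to0$, and $\la_k(\Om_k')\to1$ by \eqref{fermi}. Let $H'$ be the limit of $H_{\Om'_k}$. Both terms on the left of \eqref{add} tend to zero, and the forms of $H_{\Om_k}$ and $H_{\Om_k'}$ agree on $\Ran\gamma$. It follows that
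\[
\one(H'<1)\le\gamma_\infty\le\one(H'\le1),\qquad f(H')=f(H).
\]
The form of $H'$ extends that of $H_\Sigma$, and its spectral subspace $\mathcal V$ lies in $H^1_0(\Sigma)$. Hence $f(H')=f(H_\Sigma)$.

\emph{Step 2: the upper half-space decouples.} Let $H_+$ be the Dirichlet Laplacian of $\{x_d>t_0\}$, and let $0\le\phi\in C_c(\{x_d>t_0\})$. Elements of $\mathcal V$ vanish on $\{x_d=t_0\}$. So the trace of $e^{-tH'}\phi$ on this plane is $O(e^{-t})$ in $L^2$. On the other hand, $e^{-tH'}\phi\ge e^{-tH_+}\phi\ge c_\phi t^{-d/2-1}\phi$ for $t\ge1$. By positivity, $e^{-(t+s)H'}\phi\ge c_\phi t^{-d/2-1}e^{-sH'}\phi$. Letting $t\to\infty$, we see that $e^{-sH'}\phi$ has zero trace.

So the compression of $e^{-sH'}$ to the half-space is the semigroup $e^{-sH_+}$, and $H_+$ is a direct summand of $H'$. As $H_+$ has no eigenvalues, $\varrho(x)=\one(H_+<1)(x,x)$ for $x_d\ge t_0$. In particular $\varrho\le C(x_d-t_0)^2$ everywhere.

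\emph{Step 3: nothing lies below $t_0$.} Let $O_T=O\cap\{x_d<t_0,\ |x'|<T\}$. We pass to the limit in \eqref{remove}. Take $\phi=1$ above $t_0$. Below $t_0$, let $\phi$ vanish for $|x'|<T$ and equal $1$ for $|x'|>T_1:=T+\sqrt T$. The jump across the plane can be smoothed at no cost, by the last bound on $\varrho$. We get
\[
L|O_T|\le CT^{-1}|O_{T_1}\setminus O_T|+\omega_nT_1^n\int_{I_-}f(H_\Sigma)(x,x)\,dx_d .
\]
By \eqref{H}, the first term on the right is $O(T^{n-1/2})$. If $I_-\ne\emptyset$, the integral is strictly less than $L|I_-|$, because $\sum_{j\ge1}(v-\pi^2j^2/a^2)_+<\frac{2a}{3\pi}v^{3/2}$ for $a,v>0$. Since $|O_T|\ge\omega_nT^n|I_-|$, this is impossible for large $T$. So $I_-=\emptyset$ and $|O_T|\le CT^{-1}|O_{2T}|$. As $|O_T|$ grows at most polynomially, $O_T$ is empty. Thus $O=\HS$, and $\varrho=Lx_d^2+O(x_d^4)$ there.

\emph{Step 4: flatness at all small scales.} Consider the Weiss energy \cite{We,MTV}
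\[
\mathcal W(x,r)=r^{-d}\int_{B_r(x)}\big(|\nabla U|^2+\Lambda\one_\Om\big)-r^{-d-1}\int_{\partial B_r(x)}|U|^2,\qquad x\in\partial\Om .
\]
Stationarity under domain variations and Proposition \ref{unif}(1) give, with $C$ independent of $k$,
\[
\partial_r\mathcal W\ge2r^{-d-2}\int_{\partial B_r(x)}|(y-x)\cdot\nabla U-U|^2-Cr.
\]
Moreover $\mathcal W(x,0+)$ is $\Lambda\omega_d$ times the density of $\Om$ at $x$ \cite{MTV}, so it is at least $\Lambda\omega_d/2$.

Since $\Delta|U|^2=2|\nabla U|^2+O(|U|^2)$, a smooth average of $\mathcal W$ over radii in $(r,2r)$ is, up to $O(r^2)$, an $L^1_{loc}$-continuous linear expression in $|U|^2$ and $\one_\Om$. The part involving $|U|^2$ vanishes on $2$-homogeneous functions. By Step 3 and monotonicity, $\mathcal W(x_k,\rho_k)\to L\omega_d/2$ for all bounded $x_k\in\partial\Om_k$ and all $\rho_k\to0$.

Let $U_k=U(x_k+\rho_k\,\cdot)/\rho_k$. It follows that every limit of $a_k\cdot U_k$, with $a_k\in\R^k$ unit vectors, is $1$-homogeneous. Hence so is $\lim|U_k|$, and its positivity set is a cone of density $1/2$. The limits of $a_k\cdot U_k$ are harmonic in this cone and vanish outside it. By the Faber--Krahn inequality on the sphere, the cone is a half-space. So $\lim|U_k|=q\,(x\cdot e)_+$ with $c\le q\le C$. Therefore, in a fixed ball, $\Om_k$ is Reifenberg flat with any prescribed constant, below a scale independent of $k$.

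\emph{Step 5: smoothness.} By \cite{KT,JK}, the boundary Harnack principle holds locally in $\Om_k$ and $\Om_k\times\R$, with uniform constants. In a small fixed ball centered on $\partial\Om_k$, let $w$ be harmonic in $\Om_k$ with boundary values $|U|$. For a unit vector $a\in\R^k$, the function $\sum_ja_ju_j(x)\cosh(\sqrt{\la_j}\,t)$ is harmonic in $\Om_k\times\R$, with bounds independent of $a$ and $k$. Dividing it by $w$ and taking the supremum over $a$, we bound $U/w$ in $C^\beta$, for the Euclidean norm on $\R^k$, independently of $k$.

By Step 4, $|U|/w$ is close to $1$ in the half ball. As in \cite{MTV}, $w$ is a viscosity solution of the scalar problem $|\nabla w|=\sqrt\Lambda\,/\,|U/w|$ on $\partial\Om_k$. This forces $q=\sqrt L$, so $w$ is flat. De Silva's theorem \cite{DS} gives a uniform $C^{1,\beta'}$ bound for the boundary. If the boundary is bounded in $C^{j,\beta'}$, so is $U/w$, by \cite{DSS} applied to the same harmonic functions. The hodograph transform \cite{KN} and Schauder estimates then bound the boundary in $C^{j+1,\beta'}$. All these bounds are independent of $k$. Together with $\Om_k\to\HS$, they give the claim.
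\end{proof}

\section{The optimality condition on graphs}\label{s:graph}

In this section $x,y\in\R^n$, unless they are arguments of a kernel on $\R^d$. Put $m=3d$ and let $m_0$ be large, depending on $d$ and $\alpha$. Call $h\in C_c^\infty(\R^n)$ \emph{admissible} if
\[
\|\nabla h\|_{C^{m_0}}\le C,\qquad|h(x)-h(y)|\le C(1+|x-y|)^{1-\alpha}.
\]
Let $G=G_h$ be its epigraph. Let $p_h(x)$ be the value of $\partial_\nu\otimes\partial_\nu$ applied to the kernel of $\one(H_G<1)$, on the diagonal at $(x,h(x))$. This is the analogue of $|\nabla U|^2$. For $s\ge C$, let $\MM_s$ be the centered maximal operator over radii at most $s$, and put
\[
\phi^*=\MM_s\Big(\sum_{j=1}^m|\nabla^j\phi|\Big)+\frac{|\phi|}s,\qquad \mathfrak a=(\MM_s|\nabla h|^2)^{1/2}.
\]
Finally, let $\LL$ be the Fourier multiplier with symbol
\begin{equation}\label{symbol}
\widehat\LL(q)=\frac2\pi\int_0^1\int_{\R^n}(\la-|\zeta|^2)_+^{1/2}\,(|\zeta+q|^2-\la)_+^{1/2}\,\frac{d\zeta}{(2\pi)^n}\,d\la .
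\end{equation}

\begin{prop}\label{graph}
Let $h$ be admissible.
\begin{enumerate}
\item For $\rho\ge2$, the kernel of $\one(|H_G-1|\le1/\rho)$ and its mixed second derivatives are at most $\rho^{-1+}$ on the diagonal of $\overline G$.
\item For $\phi\in C_c^\infty(\R^n)$, $\displaystyle\Big|\int(p_h-L-\LL h)\,\phi\Big|\le C\int(\mathfrak a+s^{-\alpha})^{3/2}\phi^*$.
\item $D(G,\HS)\le C\|\nabla h\|^2_{H^m}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $1/2\le|z|\le2$ and $\eta=\dist(z,[0,\infty))>0$. Let $\Gamma_z$ be the free resolvent kernel, and write $\partial_d\Gamma_z(X)=X_d\,g_z(|X|)$. For $r=|X|\ge1$,
\begin{equation}\label{hankel}
|\Gamma_z|+|\nabla\Gamma_z|+r|g_z|+r|g_z'|\le Cr^{-n/2}e^{-c\eta r}.
\end{equation}

(1) Let $z=1+i/\rho$, let $\psi$ be supported in a unit ball $B$ with $\|\psi\|_2=1$, and let $v=(H_G-z)^{-1}\psi$. Put $a=\|v\|_{H^1(B)}$. Multiplying the equation by $\bar v$ gives $\rho^{-1}\|v\|^2_{H^1}\le Ca$. Multiplying by $\partial_d\bar v$ (Rellich's identity) then gives $\|\partial_\nu v\|^2_{L^2(\partial G)}\le Ca$. Green's representation and \eqref{hankel} give $a\le C+C\sqrt{a\log\rho}$. So $a\le C\log\rho$, and $\|\one(|H_G-1|\le1/\rho)\psi\|_2^2\le C\rho^{-1}\log\rho$. Elliptic regularity up to the boundary yields (1).

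(2) Fix $\eps=\alpha/30$. All the interpolations below are valid when $m_0$ is large.

\emph{Step 1: the Dirichlet-to-Neumann map.} If $(\Delta+z)v=0$ in $G$ and $v\in H^1$ has trace $\psi$, put $\NN_z\psi=\partial_dv-\nabla h\cdot\nabla'v$ on $\partial G$. The kernel of $\NN_z$ is symmetric. A superscript $0$ refers to $h=0$; thus $\NN_z^0=-\sqrt{-\Delta'-z}$.

The two multipliers used in (1) give $|\im z|\,\|v\|_{H^1}^2\le C\|\psi\|_2\|\NN_z\psi\|_2$, and then $\|\NN_z\psi\|_2\le C\|\psi\|_{H^1}$. In high Sobolev norms, elliptic regularity gives the bound $C/\eta$. By interpolation and duality, $\NN_z:H^j\to H^{j-1}$ has norm at most $C\eta^{-\eps}$ for $|j|\le m$.

Now take $v=\int2\partial_d\Gamma_z(\cdot-(y,h(y)))\,\psi(y)\,dy$. By the jump relations its trace is $(K_z-\omega)\psi$. Here $\omega=(1+|\nabla h|^2)^{-1}$, and $K_z$ has the \emph{antisymmetric} principal value kernel
\[
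K_z(x,y)=2t\,g_z\big(\sqrt{|x-y|^2+t^2}\big),\qquad t=h(x)-h(y).
\]
Let $T_z\psi$ be the conormal derivative of $v$. Off the diagonal, $T_z(x,y)=2(\partial_d-\nabla h(x)\cdot\nabla')\partial_d\Gamma_z(x-y,t)$. We have
\begin{equation}\label{calderon}
\NN_z\omega=\NN_zK_z-T_z,\qquad \NN^0_z=-T^0_z.
\end{equation}
For dyadic $\rho\ge1$ set
\[
\beta_\rho(y)^2=\rho^{-n-2}\int_{B'_\rho(y)}|h(x)-h(y)|^2dx,\qquad\mathfrak b(y)=\|\nabla h\|_{C^m(B'_2(y))}+\sum_\rho\rho^{2\eps}\beta_\rho(y).
\]
We have $\beta_\rho\le C\rho^{-\alpha}$ always, and $\beta_\rho\le C\mathfrak a$ for $\rho\le s$. Using interpolation for the first term, we get
\begin{equation}\label{ba}
\mathfrak b\le C(\mathfrak a+s^{-\alpha})^{9/10}.
\end{equation}
For $r=|x-y|\ge1$, \eqref{hankel} gives $|K_z|+|T_z-T_z^0|\le C|t|r^{-n/2-1}e^{-c\eta r}$. Near $y$, the distributions $K_z\delta_y\in H^{-d}$ and $T_z\delta_y\in H^{-d-1}$ depend smoothly on $\nabla h\in C^m(B'_2(y))$. So $K_z\delta_y$ and $(T_z-T^0_z)\delta_y$ are $O(\mathfrak b(y))$ in these spaces. By \eqref{calderon},
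\begin{equation}\label{weak}
\|(\NN_z-\NN_z^0)\delta_y\|_{H^{-d-1}}\le C\eta^{-\eps}\mathfrak b(y).
\end{equation}

Expand $\NN_z=\sum_{j\le l}(z+1)^j\NN^{(j)}+\widetilde\NN_z$, with $l$ large. By Cauchy's formula, \eqref{weak} holds for each $\NN^{(j)}$, with $\eta=1$. If $\mathcal P$ is the Poisson operator at $z=-1$, the resolvent identity gives
\[
\widetilde\NN_z=(z+1)^{l+1}\mathcal P^*(H_G+1)^{1-l}(H_G-z)^{-1}\mathcal P .
\]
So $\widetilde\NN_z\delta_y$ is $O(1/\eta)$ in a high Sobolev norm. The same holds for $\NN_z\delta_y$ outside $B'_{1/2}(y)$. Interpolating with \eqref{weak},
\begin{equation}\label{strong}
\|(\widetilde\NN_z-\widetilde\NN_z^0)\delta_y\|_{H^{d+1}}+\|(\NN_z-\NN_z^0)\delta_y\|_{L^2(\R^n\setminus B'_1(y))}\le C\eta^{-2\eps}\mathfrak b(y)^{1-\eps}.
\end{equation}

\emph{Step 2: a formula for $p_h$.} Write $\oint$ for $-\frac1{2\pi i}\int_{|z|=1}dz$, which turns resolvents into the projections $\one(H<1)$. On the diagonal, the kernel of $\oint\NN_z\omega$ is $p_h$. The kernel of $\oint T_z$ there is $2\partial_d^2\Pi(0)=-L$, where $\Pi$ is the convolution kernel of $\one(-\Delta<1)$. So \eqref{calderon} gives
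\begin{equation}\label{ph}
p_h(y)-L=\oint\big\langle\widetilde\NN_z\delta_y,K_z\delta_y\big\rangle+\sum_{j\le l}\big\langle\NN^{(j)}\delta_y,K^{(j)}\delta_y\big\rangle,\qquad K^{(j)}=\oint(z+1)^jK_z .
\end{equation}
The pairings are bilinear. The kernels $K^{(j)}$ are smooth, so each pairing has one regular factor.

The linearization of $K_z$ in $h$ is $K_z^1=2t\,g_z(|x-y|)$, the kernel of $[\NN^0_z,h]$. Replace $(\NN,K)$ by $(\NN^0,K^1)$ in \eqref{ph}. Since $(\NN_z^0)^2$ is a polynomial in $z$, the result is the diagonal of $-\oint\NN_z^0h\NN_z^0$. Collapsing the contour onto $[0,1]$ shows that this is $\LL h$.

\emph{Step 3: the error.} Subtract the two formulas, multiply by $\phi(y)$ and integrate. Since $\NN$ is symmetric and $K$ is antisymmetric, we may replace $\phi(y)$ by $\frac12(\phi(y)-\phi(x))$ inside the pairings. Write
\[
\NN K-\NN^0K^1=(\NN-\NN^0)K+\NN^0(K-K^1),
\]
and split with an even cutoff into the regions $|x-y|\le2$ and $|x-y|\ge1$.

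By \eqref{weak}, \eqref{strong} and the smooth dependence of $K$ on $\nabla h$, the first region contributes at most $C\int\mathfrak b^{2-\eps}\phi^*$.

In the second region the terms recombine into $\oint(\NN_zK_z-\NN_z^0K_z^1)$. We use the inequality $|\phi(x)-\phi(y)|\le C|x-y|(\phi^*(x)+\phi^*(y))$, and by symmetry keep only $\phi^*(y)$. On the annulus $\rho/2\le|x-y|\le\rho$, the Cauchy--Schwarz inequality and \eqref{strong} bound the contribution of $(\NN-\NN^0)K$ by
\[
C\rho\,\phi^*\,\mathfrak b^{1-\eps}\beta_\rho\int_0^1\eta^{-2\eps}e^{-c\eta\rho}d\eta\le C\phi^*\,\mathfrak b^{1-\eps}\rho^{2\eps}\beta_\rho .
\]
On the same annulus,
\[
|\NN_z^0(K_z-K_z^1)|\le C\rho^{-n-2}e^{-c\eta\rho}|t|\min\{1,t^2/\rho\}\le C\rho^{-n-5/2}e^{-c\eta\rho}t^2,
\]
which contributes at most $C\phi^*\beta_\rho^2$. Summing over $\rho$ again gives $C\int\mathfrak b^{2-\eps}\phi^*$. Now \eqref{ba} proves (2).

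(3) Apply Hadamard's formula to $D_\rho$ and let $\rho\to\infty$, using (1). This gives $D(G,\HS)=\int_0^1\int(p_{\tau h}-L)h\,dx\,d\tau$. Apply (2) with $\phi=h$ and let $s\to\infty$. We conclude by the maximal theorem, since $\int\mathfrak a^3\le C\int|\nabla h|^3\le C\int|\nabla h|^2$ and $\widehat\LL(q)\le C|q|^2$.
\end{proof}

\begin{lemma}[Inversion of $\LL$]\label{invert}
Let $J=(1-\Delta')^{-2m}$ and $\psi\in C_c^\infty(\R^n;\R^n)$. There is $\phi\in C_c^\infty$, supported within $2s$ of the support of $\psi$, such that $\|\phi^*\|_q\le C_q\|\psi\|_q$ for all $1<q<\infty$ and, for all admissible $h$,
\[
\Big|\int\phi\,\LL h-\int\psi\cdot J\nabla h\Big|\le Cs^{-\alpha}\|\psi\|_1 .
\]
\end{lemma}

\begin{proof}
By \eqref{symbol}, $\widehat\LL$ is radial, is positive for $q\ne0$, and is an elliptic symbol of order one for $|q|>3$. Integrating first in $\la$ shows that $\widehat\LL(q)/|q|^2\to\sigma$ as $q\to0$. For $|x|\ge1$ the kernel of $\LL$ is $-4\oint g_z(|x|)^2=O(|x|^{-n-3})$.

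A Dirac mass minus the uniform probability on $\partial B'_\rho$ equals $-\Delta'$ of a nonnegative function supported in $B_\rho'$, with integral $\rho^2/2n$. Hence $\LL=-\Delta'\LL_1$, where the kernel of $\LL_1$ is a compactly supported distribution plus a function in $\mathcal A=L^1((1+|x|)^{1/2}dx)$. The symbol of $\LL_1$ does not vanish. Apply Wiener's lemma in the algebra $\mathcal A$ at bounded frequencies, and the symbol estimates at large ones. It follows that the kernel $E$ of $J\LL_1^{-1}$ lies in $\mathcal A$, together with $m$ derivatives.

Let $E_s$ be $E$ cut off smoothly inside $B'_s$. Let $\varphi_s$ be a radial mollifier at scale $s$. Let $F_s$ be the function supported in $B_s'$ with $-\Delta'F_s=\delta_0-\varphi_s$. Set $\phi=-E_s*F_s*\mathrm{div}\,\psi$. The bound on $\phi^*$ follows from the Calder\'on--Zygmund estimate and $\|\nabla F_s\|_1\le Cs$. Moreover
\[
\int\phi\,\LL h=\int\psi\cdot(\delta_0-\varphi_s)*E_s*\LL_1\nabla h .
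\]
It remains to note that $\|E-E_s\|_1\le Cs^{-1/2}$, $|\LL_1\nabla h|\le C$ and $|\varphi_s*\nabla h|\le Cs^{-\alpha}$.
\end{proof}

\section{Regularity of the whole free boundary}\label{s:final}

\begin{prop}\label{final}
For $k$ large, $\partial\Om$ is a smooth hypersurface with curvature at most $C$. At each of its points, the inner normal is within $R^{-c}$ of the direction to the center of $B$.
\end{prop}

Fix a boundary point, use the coordinates of Proposition \ref{flat}(2), and put $r=\sqrt R=s^7$. All pastings with $\Om$ are made inside $B_{10r}$. The constant $\delta\in(0,1)$ will be fixed in Lemma \ref{Lp}. Call $z\in\mathbb Z^n\cap B'_{5r}$ \emph{good} if $\Om$ is, over $B_d'(z)$, the epigraph of a smooth function $h_z$ with $\|\nabla h_z\|_{C^{m_0}}\le\delta$. Let $Z$ be the set of the other, \emph{bad}, points. For $z\in Z$ choose $x_z\in\partial\Om$ over $z$, and let $h_z$ be the constant height of $x_z$.

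Patch the $h_z$ with a partition of unity, and cut off between $B'_{3r}$ and $B'_{4r}$. By \eqref{H} we get an admissible $h$, with constants independent of $\delta$. Over $B'_{3r}$, the sets $\Om$ and $G=G_h$ differ only within distance $C$ of the points $x_z$.

Let $N(t)$ be the number of bad points in $B'_t$. If $N(r)\ge1$, then, since $N(2r)\le Cr^n$, there is $t_*\in[r,2r]$ with
\[
N:=N(t_*+s^6)\le2N(t_*).
\]
The next two lemmas also apply, with $t_*=r$ and $N=0$, if $N(2r)=0$.

\begin{lemma}[The equation for $h$]\label{eq}
There is $\Xi\ge0$ with $\int\Xi^{3/2}\le s^{0+}N$ such that
\[
\Big|\int(p_h-L)\phi\Big|\le C\int(\Xi+s^{-1/2})\,\phi^*\qquad\text{for all }\phi\in C_c^\infty(B'_{t_*+s^6/2}).
\]
\end{lemma}

\begin{proof}
For an operator $\mathcal K$ commuting with $H_A$, define the stress tensor
\[
T[\mathcal K]_{ij}(x)=\big[2\partial_{x_i}\partial_{y_j}\mathcal K-\delta_{ij}(\nabla_x\cdot\nabla_y\mathcal K-H_A\mathcal K)\big](x,x).
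\]
Transporting the $u_j$ unitarily along a flow and using optimality, we see that $T_\Om=T[\gamma]-\Lambda\one_\Om\mathrm{Id}$ is divergence free in $\R^d$. Let $T_G=T[\one(H_G<1)]-L\one_G\mathrm{Id}$. Take $X=\phi(x')\chi((x_d-h(x'))/s)\,e_d$, where $\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. Integration by parts gives $\int T_G:\nabla X=-\int(p_h-L)\phi$. Also $|\nabla X|\le C\phi^*$. So we must estimate
\[
\Theta(x')=\int_{|x_d-h(x')|<s}|T_\Om-T_G|\,dx_d .
\]
By Proposition \ref{unif} and (F3), the integrand is at most $C/(1+|x_d-h|)$. Hence $\Theta\le s^{0+}$. It now suffices to show that $\Theta\le Cs^{-1/2}+\Xi$ with $\int\Xi\le s^{0+}N$.

Let $\rho=s^2$. Let $g_0$ be a smoothing of $\one_{[0,1]}$ at $\la=1$, at scale $1/\rho$. Let $g_1$ be a bump at the same scale such that $|\gamma-g_0(H_\Om)|\le g_1(H_\Om)$ and $|\one_{[0,1)}-g_0|\le g_1$. This is possible because $|\la_k-1|\le1/\rho$.

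Let $G'$ equal $\Om$ over $B'_{t_*+s^6-C}$ and $G$ elsewhere, so that $\#(G\triangle G')\le CN$. By finite propagation speed, the kernels of $g_i(H_\Om)$ and $g_i(H_{G'})$ agree up to $O(s^{-10})$ in the region considered. At distance at least $C$ from the points $x_z$, Proposition \ref{graph}(1) and local elliptic estimates in both variables give
\[
|T_\Om-T_G|(x)\le s^{-2+}+C\sum_g\big\|\one_{B_1(x)}\big(g(H_{G'})-g(H_G)\big)\one_{B_1(x)}\big\| .
\]
Here $g$ runs over the functions $\la^jg_i(\la)$ with $j\le2d+1$. The remaining points fill a volume $O(N)$. The integral in $x$ of each term of the sum is at most $C$ times the trace norm of $g(H_{G'})-g(H_G)$.

By Lemma \ref{ssf}, $e^{-H_{G'}}-e^{-H_G}$ is the sum of an operator of rank at most $s^{0+}N$ and one of trace norm at most $s^{-10}N$. So the resolvents of $e^{-H_{G'}}$ and $e^{-H_G}$ at $\zeta$ differ in trace norm by at most $s^{0+}N|\im\zeta|^{-1}+s^{-10}N|\im\zeta|^{-2}$. Split $g$ dyadically into $O(\log s)$ bumps of width at least $c/\rho$, and apply the Helffer--Sj\"ostrand formula to each. The required trace norm is then at most $s^{0+}N$.
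\end{proof}

Put $\mathfrak g(x)=\|\nabla h\|_{C^m(B'_1(x))}$ and $\tau_0=s^{-\alpha/10}$. Let $E_\tau$ be the union of the unit cubes in $B'_{t_*+s^6/5}$ that either lie within $C$ of $Z$, or contain the center of a ball of radius in $[1,s]$ on which the mean of $\mathfrak g$ exceeds $\tau$.

\begin{lemma}[The tilt is controlled by the bad points]\label{Lp}
If $\delta=\delta(d)$ is small, then $|E_\tau|\le s^{0+}\tau^{-15/8}N$ for $\tau_0\le\tau\le1$.
\end{lemma}

\begin{proof}
Let $p=28d/\alpha$ and
\[
\|F\|_t=\inf\big\{s^{\alpha/4}\|F_1\|_{L^p}+N^{-2/3}\|F_2\|_{L^{3/2}}:\ F=F_1+F_2\text{ on }B'_t\big\},
\]
with $F_2=0$ if $N=0$. For $t\le3r$, functions bounded by $s^{-\alpha/2}$ have norm at most $C$. Combine Lemma \ref{invert}, Proposition \ref{graph}(2) and Lemma \ref{eq}. By duality, for $t\le t_*+s^6/3$,
\[
\|J\nabla h\|_t\le C\|\mathfrak a^{3/2}\|_{t+3s}+s^{0+}.
\]
The sublinear map $F\mapsto(\MM_s|F|^{4/3})^{3/4}$ is bounded on $L^{3/2}$ and on $L^p$. Also $\mathfrak g\le C\delta$, except within $C$ of $Z$. Hence
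\[
\|\mathfrak a^{3/2}\|_{t+3s}\le C\|\mathfrak g^{3/2}\|_{t+4s}\le C\delta^{1/4}\|\mathfrak g^{5/4}\|_{t+4s}+C .
\]
The operator $J^{-1}$ is local, and $J\nabla h$ is bounded in $C^{m_0}$. So interpolation gives $\mathfrak g(x)^{5/4}\le C\int_{B_2'(x)}|J\nabla h|$. For $\delta$ small we obtain
\[
\|\mathfrak g^{5/4}\|_t\le\tfrac12\|\mathfrak g^{5/4}\|_{t+5s}+s^{0+}.
\]
Iterating about $s$ times gives $\|\mathfrak g^{5/4}\|_{t_*+s^6/4}\le s^{0+}$. The means of the corresponding $F_1$ on balls of radius at least $1$ are at most $s^{-\alpha/4+}=o(\tau_0^{5/4})$. The maximal theorem for $F_2$ gives the claim.
\end{proof}

The exponent $15/8$ is less than $2$. So the part of $\nabla h$ below a small level carries energy $o(N)$, and this is what we use now.

\begin{proof}[\bf Proof of Proposition \ref{final}]
Suppose that $N(r)\ge1$.

\emph{Step 1: truncation.} Let $\tau_1=\tau_0^{\alpha/(10d)}$ and $i\in\{0,1\}$. Consider the $2$-neighborhood of $B'_{t_*+s^6/6}\setminus E_{\tau_i}$. On it, $\nabla h$ is $O(\tau_i)$ in $C^m$. Also $h$ is $C\tau_i$-Lipschitz there: use the maximal function inequality at distances below $cs$, and admissibility above.

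Extend $h$ from this set as a $C\tau_i$-Lipschitz function on $\R^n$. Clip the extension between $\bar h\pm C\tau_i^{1-1/\alpha}$, where $\bar h$ is the mollification of $h$ at scale $\tau_i^{-1/\alpha}$. These two barriers are $C\tau_i$-Lipschitz and enclose $h$. Finally, mollify at unit scale and patch with $h$. We obtain a smooth $h_i$ that satisfies the admissibility bounds, and
\[
h_i=h\ \text{ on }B'_{t_*+s^6/6}\setminus E_{\tau_i},\qquad\|\nabla h_i\|_{C^m}\le C\tau_i,\qquad|h_i-h|\le C\tau_i^{-1/\alpha}\le Cs^{1/10}.
\]
By Lemma \ref{Lp} there is $t\in[t_*+s^2,t_*+s^6/7]$ such that $E_{\tau_0}$ has measure at most $s^{-3}N$ in the annulus $Y=\{||x'|-t|<s^2\}$. Let $u=\chi\,(h_1-h_0)$, where $\chi$ is a cutoff between $B_t'$ and $B'_{t+s}$. Then $u$ is admissible and vanishes outside $E_{\tau_0}$. Its derivatives of orders $1$ to $m+1$ are $O(\tau_1)$ everywhere, and $O(\tau)$ outside $E_\tau$ for $\tau_0\le\tau\le\tau_1$. Sum over dyadic $\tau$, using Lemma \ref{Lp}. By Proposition \ref{graph}(3),
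\begin{equation}\label{cheap}
D(G_u,\HS)\le C\|\nabla u\|_{H^m}^2\le s^{0+}\tau_1^{1/8}N=o(N).
\end{equation}

\emph{Step 2: the gain.} Let $A_1=G_{h_0+u}$. Let $A_0$ equal $\Om$ over $B'_t$ and $A_1$ elsewhere. Let $\Phi$ be the $C\tau_0$-shear defined by $h_0$. Then $\Phi A_1=G_u$, and $\Phi A_0\triangle\HS$ is bounded. By Proposition \ref{crit}, for $k$ large,
\[
\|\mathsf bf(H_{\Phi A_0})\mathsf w_{\Phi(x_z)}\|_{HS}\ge c\qquad\text{for every }z\in Z\cap B'_{t_*}.
\]
There are at least $N/2$ such points. Theorem \ref{half} and \eqref{cheap} give
\[
D(\Phi A_0,\Phi A_1)=D(\Phi A_0,\HS)-D(G_u,\HS)\ge cN .
\]

\emph{Step 3: return to $\Om$.} We have $\#(A_0\triangle A_1)\le C\tau_1^{-1/\alpha}|E_{\tau_1}|\le\tau_1^{-3/\alpha}N$. Take $\ell=\tau_1^{-8/\alpha}\le s$. By Proposition \ref{D}, passing between $D$ and $D_\ell$ and undoing the shear cost at most
\[
C(\ell^{-1/2}+\tau_0\ell^d)\,\tau_1^{-3/\alpha}N=o(N).
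\]
Let $\Om_i$ equal $A_i$ over $B'_{t+s^2/2}$ and $\Om$ elsewhere. By locality $D_\ell(\Om_0,\Om_1)=D_\ell(A_0,A_1)$. Hence $D(\Om_0,\Om_1)\ge cN$.

The set $\Om\triangle\Om_0$ lies over $E_{\tau_0}\cap Y$ and has height $O(s^{1/10})$. So $\#(\Om\triangle\Om_0)=o(N)$, and $D(\Om,\Om_1)\ge cN$. But Proposition \ref{unif}(3) gives
\[
D(\Om,\Om_1)\le R^{-1+}\tau_1^{-3/\alpha}N=o(N).
\]
This is a contradiction. Thus $N(r)=0$.

Choosing $t_*$ in $[2r,\frac52r]$ instead, the same argument gives $N(2r)=0$. In particular $\partial\Om$ is smooth near the origin. Lemma \ref{Lp} with $N=0$ shows that $E_{\tau_0}$ is empty. Therefore $|\nabla h(0)|+|\nabla^2h(0)|\le C\tau_0=CR^{-\alpha/140}$. The origin was an arbitrary point of $\partial\Om$, so the proof is complete.
\end{proof}

\end{document}
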